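\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\renewcommand{\d}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\I}{\mathrm i}
\newcommand{\id}{\mathbf 1}
\newcommand{\F}{\mathcal F}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dec}{\operatorname{dec}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Sine}{\mathrm{Sine}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{Intervals minimize the gap probability\\ in the Wigner--Dyson ensembles}
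\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the circular orthogonal, unitary and symplectic ensembles and their bulk scaling limits.
We prove that, among all sets of a given measure, an interval is the least likely to contain no eigenvalue.
More generally, its number of eigenvalues is the smallest in convex order.
The same holds for the circular $\beta$-ensemble and the $\Sine_\beta$ process whenever $\beta$ is an integer power of $2$.
In the orthogonal case we obtain a rearrangement inequality for all linear statistics.
We also treat the discrete sine process and discuss the relation to band-limited functions and to the entanglement of free fermions.
\end{abstract}

\section{Introduction}

The probability that a set contains no eigenvalue is one of the oldest objects of random matrix theory~\cite{Dys62,Meh04}.
In the bulk of the three classical symmetry classes $\beta=1,2,4$, the gap probability of an interval can be expressed by Fredholm determinants and Painlev\'e functions~\cite{JMMS80,TW96},
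and its decay for long intervals is known for every $\beta>0$~\cite{VV10}.
Other sets are much harder to handle.
Already for $\beta=2$, a finite union of intervals leads to an isomonodromic system~\cite{JMMS80} and to asymptotics involving theta functions~\cite{DIZ97}.

This paper is about the corresponding isoperimetric problem: \emph{among all sets of a given measure, which one is the least likely to be empty?}
The question arises from two directions.

\smallskip
(a) For Coulomb gases, the dependence of a hole probability on the shape of the hole is governed to leading order by potential theory, see~\cite{AR17,GN18} for the planar case.
For $N$ eigenvalues on the circle and a fixed finite union of arcs $E$, the logarithm of the gap probability is asymptotic to $\frac\beta2N^2\log\operatorname{cap}(E^c)$.
It is classical that arcs minimize the capacity at given length~\cite{Ahl73}, so an arc is optimal to this order.
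This argument gives nothing at finite $N$.
Nor does it apply on the scale of the eigenvalue spacing, where the discreteness of the spectrum matters and the correlation functions oscillate.

\smallskip
(b) For $\beta=2$, the bulk gap probability of $E$ is $\det(\id-K_E)$, where $K_E$ is the sine kernel restricted to $E$.
Donoho and Stark~\cite{DS89} conjectured that intervals maximize the largest eigenvalue of $K_E$.
This was recently proved by Abreu and Speckbacher~\cite{AS26}, and stability was studied in~\cite{Zel26}.
The analogue for time-frequency localization operators is in~\cite{NT22}, and functions of several eigenvalues are considered in~\cite{NR24,NRT26}.
These are the closest results that we know.
They belong to the determinantal setting, whereas for $\beta=1,4$ the correlations are Pfaffian.
For these two classes we know of no earlier treatment of the problem beyond the leading order in (a).

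\smallskip
We solve the problem in all three classes.
Let $X$ be the circular orthogonal, unitary or symplectic ensemble (COE, CUE, CSE), or the bulk limit of the GOE, GUE or GSE, and let $X(E)$ be the number of its points in $E$.
If $I$ is an interval with $|I|=|E|$, then
\begin{equation}\label{intro}
\E\,\phi(X(I))\le\E\,\phi(X(E))\qquad\mbox{for every convex function }\phi,
\end{equation}
see Theorems~\ref{thm:arcs} and~\ref{thm:sine}.
Thus intervals simultaneously minimize the gap probability, the number variance and all exponential moments.

Our proof uses no formula for the gap probability.
We first fold the COE along an axis and condition on the folded spectrum.
What remains random is the side of the axis on which each eigenvalue lies.
These signs form a determinantal process with a symmetric kernel (Proposition~\ref{prop:det}), hence they are negatively associated.
Folded spectra of orthogonal ensembles were studied in~\cite{BL15,BF16}, where the sum over the signs is evaluated.
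Negative association lets us apply the two-point symmetrization of~\cite{BT76}, and we obtain a rearrangement inequality for all linear statistics (Theorem~\ref{thm:rearr}).

That inequality is false for the CUE, so $\beta=2,4$ require a second step.
These ensembles arise from orthogonal ones by superposition and decimation~\cite{Dys62,Gun62,MD63}, and we show that both operations preserve \eqref{intro}.
A duplication argument and Forrester's decimation theorem~\cite{For09} extend the result to every $\beta=2^k$ with $k\in\Z$.
For the other values of $\beta$ we only treat the gap probability of two arcs, and the general statement is left as Conjecture~\ref{conj}.

\paragraph{Outline:}
The ensembles are defined and the results are stated in Section~\ref{s:results}.
Consequences for the sine kernel and the case of general $\beta$ are discussed in Section~\ref{s:relation}.
The law of the signs is found in Section~\ref{s:signs} and applied to $\beta\le1$ in Section~\ref{s:polar}.
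Section~\ref{s:dec} deals with $\beta\ge2$, and Section~\ref{s:asymptotics} with the limit $N\to\infty$.
The proofs of some auxiliary statements are collected in Section~\ref{s:lemmas}.

\section{Model and main results}\label{s:results}

\subsubsection*{The model}
Let $\T=\R/2\pi\Z$ and let $|E|$ denote Lebesgue measure.
For $\theta=(\theta_1,\dots,\theta_N)\in\T^N$, set
\begin{equation}
\Delta(\theta)=\prod_{j<k}|e^{\I\theta_j}-e^{\I\theta_k}|.
\end{equation}
The circular $\beta$-ensemble $\CE(\beta,N)$ is the random set $X=\{\theta_1,\dots,\theta_N\}$ with density proportional to $\Delta(\theta)^\beta$.
For $\beta=1,2,4$ it is the COE, CUE and CSE respectively.

We also use a lattice version.
Let $\T_M=\{2\pi k/M:k\in\Z\}\subset\T$ and $N\le M$.
The ensemble $\CE_M(\beta,N)$ is the random $N$-element subset of $\T_M$ with probabilities proportional to $\Delta(\theta)^\beta$.

We write $X(f)=\sum_{\theta\in X}f(\theta)$ and $X(E)=X(\id_E)$.
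For integrable random variables $U$ and $V$, the \emph{convex order} $U\preceq V$ means that $\E\,\phi(U)\le\E\,\phi(V)$ for all convex $\phi:\R\to\R$, where the value $+\infty$ is allowed.
We will often use the convex functions
\begin{equation}
\phi_r(x)=\max(r-x,0),\qquad r=1,2,\dots
\end{equation}
Note that $\E\,\phi_1(X(E))=\P(X(E)=0)$.

\subsubsection*{Finite $N$ results}

\begin{theorem}[Optimality of arcs]\label{thm:arcs}
Let $\beta=2^k$ with $k\in\Z$ and let $X$ have law $\CE(\beta,N)$.
If $E\subseteq\T$ is a Borel set and $I$ is an arc with $|I|=|E|$, then
\begin{equation}\label{main}
X(I)\preceq X(E).
\end{equation}
In particular, $\Var X(I)\le\Var X(E)$ and
\begin{equation}\label{gap}
\P(X(I)=0)\le\P(X(E)=0).
\end{equation}
For $\beta\in\{1,2,4\}$ and $N\ge2$, equality holds in \eqref{gap} only if $E$ is an arc up to a null set.
\end{theorem}

For the COE, more is true.
The symmetric decreasing rearrangement $f^*$ of a bounded Borel function $f:\T\to\R$ is the even function, non-increasing on $[0,\pi]$, with $|\{f^*>s\}|=|\{f>s\}|$ for all $s$.

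\begin{theorem}[Rearrangement of linear statistics]\label{thm:rearr}
Let $\beta\in\{1,\frac12,\frac14,\dots\}$ and let $X$ have law $\CE(\beta,N)$.
Then $X(f^*)\preceq X(f)$ for every bounded Borel function $f:\T\to\R$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:rearr} fails for the CUE with $N\ge3$.
In that case
\begin{equation}
\Var X(f)=\frac N{2\pi}\int_\T f^2-\int_\T f\,(p*f),\qquad p(\theta)=\left(\frac{\sin(N\theta/2)}{2\pi\sin(\theta/2)}\right)^2.
\end{equation}
Since $p(2\pi/N)=0$, there is an $a\in(0,\pi)$ with $p'(a)>0$.
The even function $p*\id_{[-a,a]}$ has second derivative $2p'(a)>0$ at the origin.
Hence $f=\id_{[-a,a]}+\id_J$ satisfies $\Var X(f)<\Var X(f^*)$ if $J$ is a short arc whose centre is close to $0$ but different from $0$.
\end{remark}

The comparison of sets also holds on the lattice.

\begin{theorem}[Lattice ensembles]\label{thm:lattice}
Let $\beta\in\{2,1,\frac12,\frac14,\dots\}$ and let $X$ have law $\CE_M(\beta,N)$.
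If $E\subseteq\T_M$ and $I$ is a set of consecutive sites of the same cardinality, then $X(I)\preceq X(E)$.
\end{theorem}

\subsubsection*{Large $N$ results}
Multiply the points of $\CE(\beta,N)$, taken in $(-\pi,\pi]$, by $N/2\pi$.
As $N\to\infty$ they converge to a stationary point process of intensity one, called $\Sine_\beta$~\cite{KS09}.
It is also the bulk limit of the Gaussian $\beta$-ensemble~\cite{VV09,Nak14}, in particular of the GOE, GUE and GSE.

\begin{theorem}[Optimality of intervals]\label{thm:sine}
Let $\beta=2^k$ with $k\in\Z$ and let $X$ be the $\Sine_\beta$ process.
If $E\subset\R$ is a Borel set of finite measure and $I$ is an interval with $|I|=|E|$, then $X(I)\preceq X(E)$.
In particular,
\begin{equation}
\min_{|E|=s}\P(X(E)=0)=\P(X([0,s])=0).
\end{equation}
\end{theorem}

Lower bounds for intervals therefore apply to all sets.
For instance, the large gap asymptotics of~\cite{VV10} give $\P(X(E)=0)\ge\exp(-(1+o(1))\beta\pi^2|E|^2/16)$ as $|E|\to\infty$, uniformly in the shape of $E$.
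We do not study the cases of equality for the limit processes.

The discrete sine process of density $\rho\in(0,1)$ is the determinantal process on $\Z$ with kernel
\begin{equation}\label{dsine}
K^\rho(j,k)=\frac{\sin(\pi\rho(j-k))}{\pi(j-k)},\qquad K^\rho(j,j)=\rho.
\end{equation}

\begin{theorem}\label{thm:dsine}
Let $X$ be the discrete sine process of density $\rho$ and let $E\subset\Z$ have $m$ elements.
Then $X(\{1,\dots,m\})\preceq X(E)$.
\end{theorem}

\section{Relation to free fermions and to general $\beta$}\label{s:relation}

For $\beta=2$ our results are statements about the spectrum of a trace class operator $0\le K_E\le\id$.
We consider three settings.
\begin{enumerate}
\item[(i)] $E\subset\R$ has finite measure and $K_E$ is the operator on $L^2(E)$ with kernel $\frac{\sin\pi(x-y)}{\pi(x-y)}$.
Its eigenvalues measure the concentration of band-limited functions on $E$.
\item[(ii)] $E\subset\Z$ is finite and $K_E$ is the restriction of \eqref{dsine} to $E$.
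\item[(iii)] $E\subseteq\T$ and $K_E$ is the $N\times N$ Toeplitz matrix with symbol $\id_E$.
\end{enumerate}
Let $h(\lambda)=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)$.
In (i) and (ii), $\Tr h(K_E)$ is the entanglement entropy of the region $E$ in the ground state of free fermions on the line and on the lattice.
In (iii), it is the entropy of $N$ consecutive sites when the Fermi sea is $E$.

\begin{corollary}\label{cor:entropy}
In each of the three settings, let $I$ be an interval (a block of consecutive sites, an arc) of the same size as $E$.
Then
\begin{equation}\label{detineq}
\det(\id-sK_I)\le\det(\id-sK_E)\quad\mbox{for all }s\le1,
\end{equation}
and $\Tr h(K_I)\le\Tr h(K_E)$.
\end{corollary}

\begin{proof}
Let $X$ be the $\Sine_2$ process, the discrete sine process or the CUE respectively.
Then $X(E)$ is distributed as a sum of independent Bernoulli variables whose parameters are the eigenvalues of $K_E$~\cite{HKPV06}.
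Hence $\E z^{X(E)}=\det(\id+(z-1)K_E)$.
As $x\mapsto z^x$ is convex for $z>0$, Theorems~\ref{thm:sine}, \ref{thm:dsine} and~\ref{thm:arcs} give \eqref{detineq} for $s<1$.
The case $s=1$ follows by continuity.

As in~\cite{KL09}, the entropy can be expressed through the counting statistics.
For $\lambda\in[0,1]$,
\begin{equation}\label{hrepr}
h(\lambda)=\int_0^\infty\d z\,\frac{\log(1-\lambda+\lambda z)-\lambda\log z}{(1-z)^2}.
\end{equation}
Indeed, both sides are continuous, vanish at $\lambda=0,1$ and have second derivative $-1/(\lambda(1-\lambda))$.
The integrand is non-negative, so we may sum over the eigenvalues and get
\begin{equation}
\Tr h(K_E)=\int_0^\infty\d z\,\frac{\log\det(\id+(z-1)K_E)-\Tr(K_E)\log z}{(1-z)^2}.
\end{equation}
Since $\Tr K_E=\Tr K_I$, the second claim follows from \eqref{detineq}.
\end{proof}

In setting (i), the corollary complements the theorem of~\cite{AS26}.
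It involves all eigenvalues, but we do not recover from it their bound on the largest one.

We expect that the restriction on $\beta$ in our theorems is due only to the method.

\begin{conjecture}\label{conj}
The comparison \eqref{main} holds for $\CE(\beta,N)$ for every $\beta>0$.
\end{conjecture}

The following special case is proved in Section~\ref{s:lemmas}.

\begin{proposition}\label{prop:twoarcs}
If $E$ is a union of two arcs, then \eqref{gap} holds for every $\beta>0$.
\end{proposition}

\section{Conditional distribution of the signs}\label{s:signs}

Let $X$ have law $\CE(\beta,N)$ or $\CE_M(\beta,N)$.
Fix $\vartheta\in\T$ and let $R\theta=2\vartheta-\theta$ be the reflection in the axis through $\vartheta$.
In the lattice case we require $\vartheta\in\frac\pi M\Z$, so that $R$ preserves $\T_M$.

Let $X_0=X\cap RX$ be the symmetric part of the configuration.
In the continuous case it is almost surely empty.
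The other points of $X$ can be written uniquely as
\begin{equation}
\vartheta+\sigma_jt_j,\qquad 0<t_1<\dots<t_n<\pi,\qquad\sigma_j\in\{-1,1\}.
\end{equation}
We call $\F=(X_0,t_1,\dots,t_n)$ the \emph{folded configuration}.
Put
\begin{equation}\label{defW}
x_j=\tan\frac{t_j}2,\qquad q_{jk}=\frac{|x_j-x_k|}{x_j+x_k},\qquad W_\beta(\sigma)=\prod_{j<k}q_{jk}^{\beta\sigma_j\sigma_k/2},
\end{equation}
and let $\mu_\beta$ be the probability measure on $\{-1,1\}^n$ proportional to $W_\beta$.

\begin{lemma}\label{lemma:cond}
Given $\F$, the vector $\sigma$ has law $\mu_\beta$.
\end{lemma}

\begin{proof}
The reference measure is invariant under $R$, so the conditional law of $\sigma$ is proportional to $\Delta^\beta$.
Since $RX_0=X_0$, the product of the distances from $\vartheta+\sigma_jt_j$ to the points of $X_0$ does not depend on $\sigma_j$.
The remaining factors that involve $\sigma$ are
\begin{equation}
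|e^{\I\sigma_jt_j}-e^{\I\sigma_kt_k}|=2\cos\frac{t_j}2\cos\frac{t_k}2\,|x_j-\sigma_j\sigma_kx_k|,
\end{equation}
and $|x_j-\sigma_j\sigma_kx_k|=|x_j^2-x_k^2|^{1/2}\,q_{jk}^{\sigma_j\sigma_k/2}$.
\end{proof}

We identify $\sigma$ with the set $S=\{j:\sigma_j=1\}$, and we write $L_S$ for the principal submatrix of $L$ indexed by $S$.
We call a probability measure $\nu$ on $\{-1,1\}^n$ \emph{balanced} if it is invariant under $\sigma\mapsto-\sigma$ and
\begin{equation}\label{Lensemble}
\nu(S)=\frac{\det L_S}{\det(\id+L)}
\end{equation}
for a real symmetric positive definite matrix $L$.
A measure of the form \eqref{Lensemble} is determinantal with the symmetric kernel $L(\id+L)^{-1}$.
The following theorem therefore applies to it.

\begin{theorem}[Lyons, Theorem~8.1 of~\cite{Lyo03}]\label{thm:lyons}
A determinantal measure on a finite set with a Hermitian kernel $0\le K\le\id$ is negatively associated.
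That is, $\Cov(F,G)\le0$ whenever $F$ and $G$ are increasing functions of disjoint sets of coordinates.
\end{theorem}

\begin{proposition}\label{prop:det}
For any distinct $x_1,\dots,x_n>0$, the measure $\mu_1$ is balanced, with
\begin{equation}\label{defL}
L_{jk}=\frac{2\sqrt{w_jx_j}\sqrt{w_kx_k}}{x_j+x_k},\qquad w_j=\prod_{l\ne j}q_{jl}^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
The symmetry $W_1(-\sigma)=W_1(\sigma)$ is clear from \eqref{defW}.
With $\sigma_j=2\eta_j-1$ we have $\sigma_j\sigma_k/2=2\eta_j\eta_k-\eta_j-\eta_k+\frac12$.
Hence $W_1(\sigma)$ is a constant multiple of
\begin{equation}
\prod_{j\in S}w_j\prod_{\substack{j,k\in S\\j<k}}\left(\frac{x_j-x_k}{x_j+x_k}\right)^2.
\end{equation}
By the Cauchy determinant formula, this equals $\det L_S$.
The matrix $L$ is symmetric and all of its principal minors are positive, so it is positive definite.
\end{proof}

To halve $\beta$, we duplicate the spins, as in Ginibre's proof of the Griffiths inequalities~\cite{Gin70}.

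\begin{proposition}\label{prop:mixture}
If $\beta\in\{1,\frac12,\frac14,\dots\}$, then $\mu_\beta$ is a convex combination of balanced measures.
\end{proposition}

\begin{proof}
For $D\subseteq\{1,\dots,n\}$, let $W^D_\beta$ and $\mu^D_\beta$ be defined from the points $x_j$ with $j\in D$ only.
Let $\tau\in\{-1,1\}^n$ and $D=\{j:\tau_j=1\}$, and write $\sigma\tau$ for the coordinatewise product.
Then
\begin{equation}
W_\beta(\sigma)W_\beta(\sigma\tau)=\prod_{j<k}q_{jk}^{\beta\sigma_j\sigma_k(1+\tau_j\tau_k)/2}=W_{2\beta}^D(\sigma_D)\,W_{2\beta}^{D^c}(\sigma_{D^c}).
\end{equation}
The sum $\sum_\tau W_\beta(\sigma\tau)$ does not depend on $\sigma$.
Summing over $\tau$ therefore shows that $\mu_\beta$ is a convex combination of the products $\mu_{2\beta}^D\otimes\mu_{2\beta}^{D^c}$.
A product of balanced measures is balanced, with a block diagonal matrix $L$.
The claim follows by induction, starting from Proposition~\ref{prop:det}.
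\end{proof}

\section{Rearrangement for $\beta\le1$}\label{s:polar}

The \emph{polarization} $f^\vartheta$ of a function $f:\T\to\R$ is defined for $t\in[0,\pi]$ by
\begin{equation}
\begin{aligned}
f^\vartheta(\vartheta+t)&=\max\{f(\vartheta+t),f(\vartheta-t)\},\\
f^\vartheta(\vartheta-t)&=\min\{f(\vartheta+t),f(\vartheta-t)\}.
\end{aligned}
\end{equation}
We show that it decreases linear statistics in convex order, even conditionally on the folded configuration.
The passage from negative dependence to convex order by Hoeffding's covariance identity is a standard device, see~\cite{Leh66,Sha00}.

\begin{proposition}\label{prop:polar}
Let $\beta\in\{1,\frac12,\frac14,\dots\}$ and let $X$, $\vartheta$ and $\F$ be as in Section~\ref{s:signs}.
For every bounded Borel function $f$ and every convex $\phi$,
\begin{equation}\label{polar}
\E\big[\phi(X(f^\vartheta))\bigm|\F\big]\le\E\big[\phi(X(f))\bigm|\F\big].
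\end{equation}
In particular, $X(f^\vartheta)\preceq X(f)$.
\end{proposition}

\begin{proof}
Write $f(\vartheta\pm t_j)=s_j\pm d_j$, so that $f^\vartheta(\vartheta\pm t_j)=s_j\pm|d_j|$.
Since $X_0$ is symmetric, $X_0(f^\vartheta)=X_0(f)$.
Define
\begin{equation}
c=X_0(f)+\sum_js_j,\qquad U=\sum_{j:\,d_j>0}|d_j|\sigma_j,\qquad V=\sum_{j:\,d_j<0}|d_j|\sigma_j.
\end{equation}
Then $c$ is determined by $\F$, and
\begin{equation}
X(f^\vartheta)=c+U+V,\qquad X(f)=c+U-V.
\end{equation}
By Lemma~\ref{lemma:cond} and Proposition~\ref{prop:mixture}, it suffices to prove $\E\,G(U,V)\le0$ when $\sigma$ has a balanced law, where
\begin{equation}
G(u,v)=\phi(c+u+v)-\phi(c+u-v).
\end{equation}
All variables are bounded, so by mollification we may assume that $\phi$ is smooth.
Then
\begin{equation}
\partial_u\partial_vG(u,v)=\phi''(c+u+v)+\phi''(c+u-v)\ge0.
\end{equation}

Let $a$ be a lower bound for $U$ and $V$.
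We have
\begin{multline}\label{Gexpand}
G(U,V)=G(U,a)+G(a,V)-G(a,a)\\+\int_a^\infty\d u\int_a^\infty\d v\,\partial_u\partial_vG(u,v)\,\id_{U>u}\id_{V>v}.
\end{multline}
Let $V'$ be a copy of $V$ which is independent of $U$.
Applying \eqref{Gexpand} to $(U,V)$ and to $(U,V')$ gives
\begin{equation}
\E\,G(U,V)-\E\,G(U,V')=\int_a^\infty\d u\int_a^\infty\d v\,\partial_u\partial_vG(u,v)\Cov(\id_{U>u},\id_{V>v}).
\end{equation}
The variables $U$ and $V$ are increasing functions of disjoint sets of signs, so the covariance is non-positive by Theorem~\ref{thm:lyons}.
Finally, $G$ is odd in $v$ and the law of $V'$ is symmetric, hence $\E\,G(U,V')=0$.
\end{proof}

Next we iterate.
Call $f$ an \emph{$M$-step function} if it is constant on each of the $M$ arcs of length $2\pi/M$ centred at the points of $\T_M$.
We disregard the values at the endpoints of these arcs, which almost surely carry no point of $X$.
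Polarizations with $\vartheta\in\frac\pi M\Z$ preserve this class.
The following fact is familiar from discrete symmetrization, see~\cite{Pru98}.
A proof is included in Section~\ref{s:lemmas}.

\begin{lemma}\label{lemma:sort}
Finitely many polarizations with $\vartheta\in\frac\pi M\Z$ turn any $M$-step function into one whose superlevel sets are arcs centred at $0$ or at $\pi/M$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:rearr}]
Let $f_M$ be the $M$-step function obtained by averaging $f$ over each arc, so that $\|f_M-f\|_1\to0$ as $M\to\infty$.
Let $g_M$ be obtained from $f_M$ by Lemma~\ref{lemma:sort}.
By Proposition~\ref{prop:polar},
\begin{equation}\label{stepcomp}
X(g_M)\preceq X(f_M).
\end{equation}
For every $s$, the sets $\{g_M>s\}$ and $\{f_M^*>s\}$ are arcs of equal length whose centres are at most $\pi/M$ apart.
Integrating over $s$ gives $\|g_M-f_M^*\|_1\le4\pi\|f\|_\infty/M$.
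Moreover,
\begin{equation}
\|f_M^*-f^*\|_1=\int_\R\d s\,\big||\{f_M>s\}|-|\{f>s\}|\big|\le\|f_M-f\|_1.
\end{equation}
Hence $\|g_M-f^*\|_1\to0$.

By rotation invariance, $\E|X(g)|\le\frac N{2\pi}\|g\|_1$ for any $g$.
Thus $X(f_M)\to X(f)$ and $X(g_M)\to X(f^*)$ in $L^1$.
These variables are bounded by $N\|f\|_\infty$ and convex functions are locally Lipschitz, so \eqref{stepcomp} passes to the limit.
\end{proof}

For the case of equality we need an axis for which both $U$ and $V$ can be non-zero.
It is provided by the next lemma, which is also proved in Section~\ref{s:lemmas}.

\begin{lemma}\label{lemma:axis}
Suppose that the Borel set $E\subseteq\T$ is not an arc up to a null set.
Then there is a $\vartheta\in\T$ such that both of the sets
\begin{equation}
\begin{aligned}
A&=\{t\in(0,\pi):\vartheta+t\in E,\ \vartheta-t\notin E\},\\
B&=\{t\in(0,\pi):\vartheta+t\notin E,\ \vartheta-t\in E\}
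\end{aligned}
\end{equation}
have positive measure.
\end{lemma}

\begin{proposition}\label{prop:strict}
Let $X$ have law $\CE(1,N)$ and let $1\le r\le N-1$.
If $E$ is not an arc up to a null set and $I$ is an arc with $|I|=|E|$, then $\E\,\phi_r(X(I))<\E\,\phi_r(X(E))$.
\end{proposition}

\begin{proof}
Take $\vartheta$, $A$ and $B$ from Lemma~\ref{lemma:axis}, and define $E^\vartheta$ by $\id_{E^\vartheta}=(\id_E)^\vartheta$.
Theorem~\ref{thm:rearr} gives $X(I)\preceq X(E^\vartheta)$.
It is therefore enough to show that \eqref{polar}, with $f=\id_E$ and $\phi=\phi_r$, is strict with positive probability.

With positive probability, one folded point $t_b$ lies in $B$ and the other $N-1$ lie in $A$.
Condition on such an $\F$ and let $Z=\#\{j\ne b:\sigma_j=1\}$.
Then $X(E)=Z+\id_{\sigma_b=-1}$ and $X(E^\vartheta)=Z+\id_{\sigma_b=1}$, so
\begin{equation}
\phi_r(X(E))-\phi_r(X(E^\vartheta))=\sigma_b\,\id_{Z<r}.
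\end{equation}
Since $\sigma_b$ is symmetric, we have to prove that
\begin{equation}\label{strictgoal}
\mu_1(Z<r\mid\sigma_b=1)>\mu_1(Z<r\mid\sigma_b=-1).
\end{equation}

Let $L^-$ be the matrix \eqref{defL} with row and column $b$ deleted.
Let $L^+=L^--\ell\ell^T/L_{bb}$ be the Schur complement, where $\ell=(L_{jb})_{j\ne b}\ne0$.
Both matrices are positive definite.
Given $\sigma_b=\pm1$, the other signs have the law \eqref{Lensemble} with matrix $L^\pm$.
The generating function of $Z$ is then $\det(\id+zL^\pm)/\det(\id+L^\pm)$.
Hence $Z$ is distributed as a sum of $N-1$ independent Bernoulli variables with parameters $\lambda_j^\pm/(1+\lambda_j^\pm)\in(0,1)$, where $\lambda_j^\pm$ are the ordered eigenvalues of $L^\pm$.

We have $\lambda_j^+\le\lambda_j^-$ for all $j$, and at least one inequality is strict because the traces differ.
The derivative of $\P(Z<r)$ in one of the parameters is minus the probability that the other $N-2$ variables add up to $r-1$.
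This probability is positive since $0\le r-1\le N-2$, and \eqref{strictgoal} follows.
\end{proof}

\section{Extension to $\beta\ge2$ by decimation}\label{s:dec}

Let $Y$ be a random configuration of $rN$ points on $\T$, possibly with multiplicities.
Label its points in increasing order in $[0,2\pi)$.
Choose a residue class modulo $r$ uniformly and independently of $Y$, and keep the $N$ points whose labels lie in this class.
We denote the result by $\dec_rY$.

\begin{proposition}\label{prop:rounding}
Let $X=\dec_rY$ and let $\phi$ be convex.
Let $\widehat\phi$ be the convex function which agrees with $\phi$ on $\Z$ and is affine between consecutive integers.
Then for every Borel set $E$ and every arc $I$,
\begin{equation}\label{rounding}
\E\,\phi(X(E))\ge\E\,\widehat\phi\big(Y(E)/r\big),\qquad\E\,\phi(X(I))=\E\,\widehat\phi\big(Y(I)/r\big).
\end{equation}
Consequently, $Y(I)\preceq Y(E)$ implies $X(I)\preceq X(E)$.
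\end{proposition}

\begin{proof}
Given $Y$, the variable $X(E)$ is integer valued and has mean $Y(E)/r$.
Jensen's inequality for $\widehat\phi$ gives the first claim.

The points of $Y$ in an arc have consecutive labels modulo $rN$.
Hence $X(I)$ only takes the values $\lfloor Y(I)/r\rfloor$ and $\lceil Y(I)/r\rceil$.
The function $\widehat\phi$ is affine between them, so Jensen's inequality is an equality in this case.
\end{proof}

We use the following known identities.
The superposition $Y'+Y''$ is the union counted with multiplicity.

\begin{proposition}[Dyson--Gunson~\cite{Dys62,Gun62}, Mehta--Dyson~\cite{MD63}, Forrester~\cite{For09}]\label{prop:known}
\leavevmode
\begin{enumerate}
\item[(a)] If $Y'$ and $Y''$ are independent with law $\CE(1,N)$, then $\dec_2(Y'+Y'')$ has law $\CE(2,N)$.
\item[(b)] If $r\ge2$ is an integer and $Y$ has law $\CE(2/r,rN)$, then $\dec_rY$ has law $\CE(2r,N)$.
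\end{enumerate}
\end{proposition}

In terms of densities, (b) says the following.
Fix $\theta\in\T^N$ and integrate $\Delta(\theta,\psi)^{2/r}$ over all $\psi$ which have exactly $r-1$ points in each of the $N$ arcs between the points of $\theta$.
The result is a constant multiple of $\Delta(\theta)^{2r}$.
This is the circular case of Theorem~1 of~\cite{For09}, with $r+1$ there equal to our $r$ and with all $\alpha_j=1+2/r$.
The CSE only requires the case $r=2$, which is due to~\cite{MD63}.

Part (a) remains exact on the lattice, although $Y'$ and $Y''$ may now share sites.
We verify this in Section~\ref{s:lemmas} by adapting Gunson's argument.

\begin{lemma}\label{lemma:gunson}
If $Y'$ and $Y''$ are independent with law $\CE_M(1,N)$, then $\dec_2(Y'+Y'')$ has law $\CE_M(2,N)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:arcs}]
For $\beta\le1$, \eqref{main} follows from Theorem~\ref{thm:rearr} with $f=\id_E$ and from rotation invariance.

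For $\beta=2$, take $Y'$ and $Y''$ as in Proposition~\ref{prop:known}(a).
We apply the case $\beta=1$ to one of them while conditioning on the other.
This gives
\begin{equation}\label{superpose}
Y'(I)+Y''(I)\preceq Y'(I)+Y''(E)\preceq Y'(E)+Y''(E),
\end{equation}
and \eqref{main} follows from Proposition~\ref{prop:rounding}.

For $\beta=2^k$ with $k\ge2$, put $r=2^{k-1}$.
Then $2/r\in\{1,\frac12,\frac14,\dots\}$, so \eqref{main} is already known for $\CE(2/r,rN)$.
Propositions~\ref{prop:rounding} and~\ref{prop:known}(b) transfer it to $\CE(\beta,N)$.

Now let $N\ge2$ and suppose that $E$ is not an arc up to a null set.
In particular, $0<|I|<2\pi$.
For $\beta=1$, \eqref{gap} is strict by Proposition~\ref{prop:strict} with $r=1$.
For $\beta=2,4$ we have $X=\dec_2Y$, and \eqref{rounding} with $\phi=\phi_1$ gives
\begin{equation}\label{gapdiff}
\P(X(E)=0)-\P(X(I)=0)\ge\tfrac12\big(\E\,\phi_2(Y(E))-\E\,\phi_2(Y(I))\big).
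\end{equation}
For $\beta=4$, $Y$ has law $\CE(1,2N)$, and the right-hand side is positive by Proposition~\ref{prop:strict} with $r=2$.

For $\beta=2$, the event $Y'(I)=1$ has positive probability, and on this event $\phi_2(Y'(I)+\cdot)=\phi_1$.
By Proposition~\ref{prop:strict} for $Y''$, the first comparison in \eqref{superpose} is strict when tested against $\phi_2$.
Hence the right-hand side of \eqref{gapdiff} is again positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Regard $\id_E$ as an $M$-step function.
By Lemma~\ref{lemma:sort}, finitely many polarizations with $\vartheta\in\frac\pi M\Z$ turn $E$ into a set of consecutive sites.
For $\beta\le1$, the claim thus follows from Proposition~\ref{prop:polar} and rotation invariance.
For $\beta=2$, the case $\beta=1$ gives \eqref{superpose} as before, and we conclude by Proposition~\ref{prop:rounding} and Lemma~\ref{lemma:gunson}.
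\end{proof}

\section{Asymptotics}\label{s:asymptotics}

Let $X_N$ be $\CE(\beta,N)$ rescaled to the interval $(-N/2,N/2]$.
By Proposition~2.9 of~\cite{DHLM21}, $X_N$ converges to the $\Sine_\beta$ process $X$ in the local topology.
That is, $\E\,F(X_N)\to\E\,F(X)$ for every bounded Borel function $F$ which depends only on the points in a bounded set.

\begin{proof}[Proof of Theorem~\ref{thm:sine}]
Suppose first that $E$ is bounded.
For large $N$, both $E$ and $I$ lie in $(-N/2,N/2)$, and Theorem~\ref{thm:arcs} applies to $X_N$.
The function $\phi_r$ is bounded on $[0,\infty)$, so local convergence gives
\begin{equation}\label{puts}
\E\,\phi_r(X(I))\le\E\,\phi_r(X(E)),\qquad r=1,2,\dots
\end{equation}
For unbounded $E$, apply \eqref{puts} to $E\cap[-T,T]$ and to the interval of the same measure which is concentric with $I$.
As $T\to\infty$, bounded convergence yields \eqref{puts} for $E$ and $I$.

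Both $X(I)$ and $X(E)$ have mean $|E|$.
Since $\max(x-r,0)=\phi_r(x)+x-r$, the inequality \eqref{puts} also holds for the functions $\max(x-r,0)$.
A convex $\phi$ can be written on the non-negative integers as
\begin{equation}
\phi(m)=\phi(0)+(\phi(1)-\phi(0))m+\sum_{r\ge1}c_r\max(m-r,0)
\end{equation}
with $c_r=\phi(r+1)-2\phi(r)+\phi(r-1)\ge0$.
Monotone convergence now gives $X(I)\preceq X(E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dsine}]
Identify $k\in\Z$ with $2\pi k/M\in\T_M$.
For large $M$, this is injective on $E\cup\{1,\dots,m\}$.
By the Vandermonde formula, $\CE_M(2,N)$ is the determinantal process of the projection onto $N$ consecutive Fourier modes.
Up to conjugation, its kernel is
\begin{equation}
\frac{\sin(\pi N(j-k)/M)}{M\sin(\pi(j-k)/M)}.
\end{equation}
For $N=\lfloor\rho M\rfloor$ and $M\to\infty$, this converges to \eqref{dsine}.
Hence the law of the configuration on any fixed finite set converges, and Theorem~\ref{thm:lattice} passes to the limit.
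\end{proof}

\section{Proof of lemmas}\label{s:lemmas}

The first two proofs use an elementary observation.
Any ordered pair of distinct points of $\T$ can be written uniquely as $(\vartheta+t,\vartheta-t)$ with $\vartheta\in\T$ and $t\in(0,\pi)$, and for any $\theta_0$,
\begin{equation}\label{cosdiff}
\cos(\vartheta+t-\theta_0)-\cos(\vartheta-t-\theta_0)=2\sin(\theta_0-\vartheta)\sin t.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lemma:sort}]
Let $\theta_0=\pi/(2M)$ and $\Lambda(f)=\sum_{\theta\in\T_M}f(\theta)\cos(\theta-\theta_0)$.
We only use those $\vartheta\in\frac\pi M\Z$ for which $\sin(\theta_0-\vartheta)>0$.
Such a polarization permutes the values of $f$ on $\T_M$.
By \eqref{cosdiff}, it strictly increases $\Lambda$ unless it leaves $f$ unchanged.
After finitely many steps we therefore reach a function $g$ which is fixed by all of these polarizations.

Let $\theta,\theta'\in\T_M$ satisfy $\cos(\theta-\theta_0)>\cos(\theta'-\theta_0)$, and write $(\theta,\theta')=(\vartheta+t,\vartheta-t)$.
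Then $\vartheta\in\frac\pi M\Z$, and $\sin(\theta_0-\vartheta)>0$ by \eqref{cosdiff}.
Hence $g(\theta)\ge g(\theta')$.
This means that $g(2\pi k/M)$ is non-increasing along the first $M$ terms of the sequence $k=0,1,-1,2,-2,\dots$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:axis}]
After a rotation, we may assume that $m=\int_E\d\theta\,e^{\I\theta}$ is real and non-negative.
For $\vartheta\in(-\pi,0)$,
\begin{equation}
\int_A\d t\,\sin t-\int_B\d t\,\sin t=\int_E\d\theta\,\sin(\theta-\vartheta)=-m\sin\vartheta\ge0.
\end{equation}
For these $\vartheta$, $|B|>0$ therefore implies $|A|>0$.

Suppose that $|B|=0$ for all $\vartheta\in(-\pi,0)$.
By Fubini's theorem and \eqref{cosdiff} with $\theta_0=0$, the set of pairs $(\theta,\theta')\in E^c\times E$ with $\cos\theta>\cos\theta'$ is null.
Let $I$ be the open arc centred at $0$ with $|I|=|E|$.
Then $(I\setminus E)\times(E\setminus I)$ is null.
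Its two factors have the same measure, so $E=I$ up to a null set, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:gunson}]
Let $v(\theta)$ be the row vector $(e^{\I\kappa\theta})_\kappa$, where $\kappa$ runs from $-\frac{N-1}2$ to $\frac{N-1}2$ in steps of one.
For $\theta_1\le\dots\le\theta_N\le\theta_1+2\pi$, the Vandermonde formula reads
\begin{equation}\label{vandermonde}
\det\big(v(\theta_j)\big)_{j=1}^N=\I^{N(N-1)/2}\Delta(\theta).
\end{equation}

Let $0\le u_1\le\dots\le u_{2N}<2\pi$.
We evaluate in two ways the determinant of the $2N\times2N$ matrix with rows $(v(u_j),(-1)^jv(u_j))$.
In the Laplace expansion along the first $N$ columns, all terms have the same sign.
On the other hand, adding the first $N$ columns to the last $N$ makes the matrix block triangular after a permutation of the rows.
Taking absolute values, we get Gunson's identity
\begin{equation}\label{gunson}
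\sum_{S\subset\{1,\dots,2N\},\,\#S=N}\Delta(u_S)\Delta(u_{S^c})=2^N\Delta(u_1,u_3,\dots)\,\Delta(u_2,u_4,\dots).
\end{equation}
Suppose that $u$ is a possible value of $Y'+Y''$ with $d$ doubly occupied sites.
Then each pair $(Y',Y'')$ with superposition $u$ appears $2^d$ times in \eqref{gunson}, and all other terms vanish.
Hence $\P(Y'+Y''=u)$ is proportional to $2^{-d}\Delta(u_1,u_3,\dots)\Delta(u_2,u_4,\dots)$.

Now choose a parity class.
Let $0\le\theta_1<\dots<\theta_N<2\pi$ be the points that are kept, and set $\theta_{N+1}=\theta_1+2\pi$.
Let $\psi_j$ be the term which follows $\theta_j$ in the sequence $u$, with $u_{2N+1}=u_1+2\pi$.
This gives a bijection from the pairs ($u$, parity) to the pairs $(\theta,\psi)$ of lattice points with $\theta_j\le\psi_j\le\theta_{j+1}$ and with the $\psi_j$ distinct in $\T$.
Moreover, $d$ is the number of $j$ with $\psi_j\in\{\theta_j,\theta_{j+1}\}$.
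The probability of $\theta$ is therefore proportional to
\begin{equation}\label{trapezoid}
\Delta(\theta)\sideset{}{'}\sum_{\theta_1\le\psi_1\le\theta_2}\cdots\sideset{}{'}\sum_{\theta_N\le\psi_N\le\theta_{N+1}}\Delta(\psi),
\end{equation}
where the sums run over $\frac{2\pi}M\Z$ and the prime gives weight $\frac12$ to the two endpoints.
The terms with coinciding $\psi_j$ vanish.

These sums telescope:
\begin{equation}
\sideset{}{'}\sum_{a\le\psi\le b}e^{\I\kappa\psi}=g_\kappa(b)-g_\kappa(a),\qquad
g_\kappa(\theta)=\begin{cases}\dfrac{e^{\I\kappa\theta}}{2\I\tan(\pi\kappa/M)},&\kappa\ne0,\\[2ex] M\theta/2\pi,&\kappa=0.\end{cases}
\end{equation}
Here $g_\kappa$ is well defined because $|\kappa|<M/2$.
By \eqref{vandermonde} and multilinearity, the multiple sum in \eqref{trapezoid} is a constant times
\begin{equation}\label{diffdet}
\det\big(g_\kappa(\theta_{j+1})-g_\kappa(\theta_j)\big)_{j,\kappa}.
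\end{equation}

If $N$ is even, all $\kappa$ are half-integers and $g_\kappa(\theta_{N+1})=-g_\kappa(\theta_1)$.
The matrix in \eqref{diffdet} is then a fixed matrix times $(g_\kappa(\theta_j))_{j,\kappa}$, so \eqref{diffdet} is a constant multiple of \eqref{vandermonde}.

If $N$ is odd, the sum of all rows equals $M$ in the column $\kappa=0$ and vanishes elsewhere.
Hence \eqref{diffdet} is a constant times the minor with $j<N$ and $\kappa\ne0$.
Subtracting consecutive rows in \eqref{vandermonde}, whose column $\kappa=0$ consists of ones, gives the same minor up to a constant.

In both cases, \eqref{trapezoid} is proportional to $\Delta(\theta)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twoarcs}]
Let $G=|E|$.
We may assume that the two arcs of $E$ are disjoint.
Denote their lengths by $g$ and $G-g$, and those of the complementary arcs by $\ell_1$ and $\ell_2$.
The gap probability is a constant times $\sum_{k=0}^NZ_k(g)$, where $Z_k(g)$ is the integral of $\Delta(\theta)^\beta$ over
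\begin{equation}
0\le\theta_1\le\dots\le\theta_k\le\ell_1,\qquad\ell_1+g\le\theta_{k+1}\le\dots\le\theta_N\le\ell_1+g+\ell_2.
\end{equation}
This domain is convex in $(\theta,g)$.
On it, $\Delta(\theta)=\prod_{i<j}2\sin\frac{\theta_j-\theta_i}2$ is log-concave.
Marginals of log-concave functions are log-concave~\cite{Pre73}, so $Z_k$ is log-concave on $[0,G]$.

The reflection $\theta\mapsto\ell_1-\theta$ shows that $Z_k(g)=Z_k(G-g)$.
Hence $Z_k(g)\ge Z_k(0)$ for every $k$.
The case $g=0$ is that of a single arc of length $G$, so summing over $k$ gives \eqref{gap}.
\end{proof}

\end{document}
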